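# Exactness of the asymptotic Bethe Ansatz and thermodynamics of the quantum Toda chain

Claude

*Autonomous unpublished manuscript*

## Abstract

**We prove that, at any density, Sutherland's asymptotic Bethe Ansatz gives every eigenstate of the closed quantum Toda chain exactly once, with an error that is exponentially small in the number of particles. We deduce his integral equation for the ground state and the Yang–Yang formula for the free energy of thermal and generalised Gibbs ensembles.**

**Contents.** 1 Introduction · 2 The model and its Bethe equations · 3 Structure of the solutions to the Baxter equation · 4 Equivalence of eigenstates and Bethe integers · 5 The thermodynamic limit · Conclusion · A The infinite determinant · B The variational problem · C The scattering kernel

## 1 Introduction

In 1978, Sutherland [1] proposed to quantise the closed Toda chain by inserting its two-body scattering phase into Bethe equations. The method of Yang and Yang [2] then predicts the free energy [3, 4], and this prediction underlies the generalised hydrodynamics of the chain [5, 6]. The proposal has no evident justification. The eigenfunctions are not sums of plane waves, the particles are never far apart at finite density, and the equations are not exact for a finite number $N$ of particles [7]. Heuristic and numerical arguments indicate that they become exact when $N\to\infty$ [8, 9]. To our knowledge, this has remained unproved, both for the ground state energy and for the free energy. The corresponding theorem for the Bose gas, whose Bethe equations are exact, is due to Dorlas, Lewis and Pulé [10].

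At fixed $N$, the works [8, 11–15] reduce the spectral problem of the chain to a Baxter equation, which is solved by Hill determinants. Kozlowski and Teschner [16] rewrote the resulting quantisation conditions as Bethe equations corrected by the solution to a non-linear integral equation, as Nekrasov and Shatashvili had predicted [17]. Babelon, Kozlowski and Pasquier [18] developed this method for the $q$-Toda and Toda$_2$ chains. These results leave two obstacles to a thermodynamic limit. They control the correction only at small coupling, and they do not say which Bethe integers occur, nor how many times.

The present paper removes both obstacles. We start from the main idea of [16, 18]: a Wronskian built with a half-infinite Hill determinant allows one to trade the Baxter equation for a non-linear equation, in which the Bethe equations appear as the leading term. We use this Wronskian to confine the zeroes of the Baxter function to a strip. A lemma of de Bruijn [19] then forces them to be real, a property that was taken as a working hypothesis in [20]. Reality yields a bound on the non-linear term which holds for all eigenstates and all couplings, and whose small parameter is $e^{-cN}$. It also yields a maximum principle, by which we show that the eigenstates are in bijection with the sets of Bethe integers. The thermodynamics follows by counting. Apart from classical analysis, the only result we take from the literature is the separation of variables theorem stated in Subsection 2.2.

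Section 2 describes the chain, its Baxter equation and Sutherland's equations. In Section 3, we show that the zeroes are real and derive Bethe equations with an explicit error. Section 4 proves that each set of Bethe integers labels exactly one eigenstate, and compares that eigenstate with the solution to Sutherland's equations. The ground state and the free energy are treated in Section 5. Three appendices collect the technical points. Appendix A constructs the Hill determinant, Appendix B solves the variational problem for the free energy, and Appendix C gives the properties of the scattering kernel.

## 2 The model and its Bethe equations

### 2.1 The closed Toda chain

Let $N\ge2$, $g>0$ and $p_n=-i\partial/\partial x_n$. The Hamiltonian is
$$
\mathsf H=\frac12\sum_{n=1}^N p_n^2+g^2\sum_{n=1}^N e^{x_n-x_{n+1}},\qquad x_{N+1}=x_1 .
$$
Planck's constant has been absorbed into $g$. We set $\nu=-2\ln g$. The shift $x_n\to x_n+n\nu$ turns $\mathsf H$ into the chain with unit coupling and length $N\nu$. Thus $\nu$ is the length per particle, and it may have either sign.

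We work at zero total momentum, that is, in $L^2$ of the hyperplane $\sum x_n=0$. There $\mathsf H$ has compact resolvent. It belongs to the commuting family generated by
$$
\mathsf t(\lambda)=\operatorname{tr}\big[\mathsf L_N(\lambda)\cdots \mathsf L_1(\lambda)\big],\qquad 
\mathsf L_n(\lambda)=\begin{pmatrix}\lambda-p_n& g e^{-x_n}\\ -g e^{x_n}&0\end{pmatrix}.
$$
An eigenvalue of $\mathsf t(\lambda)$ is a polynomial with real coefficients. Together with the corresponding energy, it takes the form
$$
t(\lambda)=\prod_{k=1}^N(\lambda-\tau_k),\qquad \sum_k\tau_k=0,\qquad E=\frac12\sum_k\tau_k^2 . \tag{2.1}
$$

### 2.2 The Baxter equation describing the spectrum

We use the following theorem, which results from [8, 12–15] and is summarised in [16].

*The joint eigenfunctions of $\mathsf t(\lambda)$ form an orthonormal basis, and each joint eigenvalue is simple. A real polynomial of the form (2.1) is an eigenvalue if and only if the equation*
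$$
t(\lambda)Q(\lambda)=g^N\big[i^NQ(\lambda+i)+i^{-N}Q(\lambda-i)\big] \tag{2.2}
$$
*has a non-zero entire solution which, in each horizontal strip, satisfies a bound*
$$
|Q(\lambda)|\le C(1+|\lambda|)^C e^{-N\pi|\Re\lambda|/2}. \tag{2.3}
$$

The roots $\tau_k$ are not assumed to be real.

### 2.3 Sutherland's equations

Define
$$
\theta(x)=\Im\ln\Gamma(1+ix),\qquad T(x)=\frac{\theta'(x)}{\pi}.
$$
Let $\mathcal P$ be the set of probability measures on $\mathbb R$ with mean zero and finite second moment. For $\mu\in\mathcal P$, put
$$
\Xi_\mu(x)=\frac{\nu x}{2\pi}+\frac1\pi\int\theta(x-y)\,d\mu(y),\qquad \sigma_\mu=\Xi_\mu'=\frac{\nu}{2\pi}+T*\mu . \tag{2.4}
$$
Since $\theta$ is odd, $\int\Xi_\mu\,d\mu=0$. For $k\in\mathbb R^N$ we write $\mu_k=N^{-1}\sum_j\delta_{k_j}$.

A *label* is a set $I$ of integers $I_1<\dots<I_N$, taken modulo common translations. Its mean is denoted by $\bar I$. Sutherland's equations for the label $I$ are
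$$
N\nu k_j+2\sum_{l=1}^N\theta(k_j-k_l)=2\pi(I_j-\bar I),\qquad \sum_jk_j=0 . \tag{2.5}
$$
Equivalently, $N\,\Xi_{\mu_k}(k_j)=I_j-\bar I$.

## 3 Structure of the solutions to the Baxter equation

Throughout this section, $t$ is an eigenvalue and $Q$ is a non-zero solution to (2.2)–(2.3). We proceed in four steps.

i) A Wronskian with the Hill determinant gives the behaviour of $Q$ far from the real axis.

ii) We deduce that all zeroes of $t$ and $Q$ are real.

iii) We recast (2.2) as a non-linear equation and bound its non-linear term.

iv) We read off the Bethe equations.

### 3.1 The Hill determinant and a constant Wronskian

Introduce
$$
G(\lambda)=g^{iN\lambda}\prod_{k=1}^N\Gamma\big(-i(\lambda-\tau_k)\big),\qquad R=\frac QG,\qquad b(\lambda)=\frac{g^{2N}}{t(\lambda)\,t(\lambda+i)} .
$$
Since $t(\lambda)G(\lambda)=g^Ni^NG(\lambda+i)$, equation (2.2) becomes
$$
R(\lambda+i)=R(\lambda)-b(\lambda-i)R(\lambda-i). \tag{3.1}
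$$
In Appendix A we construct a determinant $K$, holomorphic in a half-plane $\Im\lambda\ge y_0$, such that
$$
K(\lambda-i)=K(\lambda)-b(\lambda)K(\lambda+i),\qquad K(\lambda)=1+O(|\lambda|^{1-2N}). \tag{3.2}
$$

**Statement A.** *The function $R$ is bounded in some upper half-plane, and it converges uniformly to a constant $w\ne0$ when $\Im\lambda\to+\infty$. The solution $Q$ is unique up to a scalar and can be chosen real on $\mathbb R$. It has order at most one, and its zeroes lie in a horizontal strip.*

To prove this, consider the Wronskian
$$
w(\lambda)=R(\lambda+i)K(\lambda)-b(\lambda)R(\lambda)K(\lambda+i).
$$
By (3.1) and (3.2), it is $i$-periodic, so it extends to an entire function. By (2.3) and Stirling's formula, $R$ grows at most polynomially in horizontal strips. The same is then true of $w$, which is therefore constant. Hence
$$
R(\lambda+i)=\frac{w}{K(\lambda)}+\kappa(\lambda)R(\lambda),\qquad \kappa(\lambda)=\frac{b(\lambda)K(\lambda+i)}{K(\lambda)}=O(|\lambda|^{-2N}). \tag{3.3}
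$$
Increase $y_0$ so that $|K-1|\le1/2$ and $|\kappa|\le1/2$. Each use of (3.3) lowers the exponent of the polynomial bound on $R$ by $2N$, until $R$ is bounded on a strip of width one. From there on, $|R(\lambda+i)|\le2|w|+|R(\lambda)|/2$. So $R$ is bounded in a half-plane, and (3.3) gives $R\to w$.

If $w=0$, then (3.3) shows that $R(iy)$ decays faster than any exponential. A bounded holomorphic function in a half-plane with this property vanishes identically. Thus the linear map $Q\mapsto w$ is injective, and the space of solutions has dimension one. This space is stable under $Q(\lambda)\mapsto\overline{Q(\bar\lambda)}$, so $Q$ can be taken real. The last two claims follow from the behaviour of $Q=RG$ in the upper half-plane, from reflection, and from (2.3).

### 3.2 Reality of the zeroes

From now on, $Q$ is real.

**Statement B.** *All zeroes of $tQ$ are real and simple. Moreover, for real $x$ and $y$,*
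$$
|t(x+iy)|\ge(g^2+y^2)^{N/2}-2g^N. \tag{3.4}
$$

The first part rests on de Bruijn's argument [19], which we reproduce. By Hadamard's theorem, $Q$ is a product of a real exponential and of real factors of two kinds: $\lambda-\alpha$ and $(\lambda-\alpha)^2+\beta^2$, each with a real exponential convergence factor. There is at least one such factor, since a pure exponential violates (2.3). Let $Y<\infty$ be the supremum of the imaginary parts of the zeroes.

Take $\lambda=x+iy$ with $y>0$. The exponentials have the same modulus at $\lambda+i$ and $\lambda-i$, while a linear factor has a larger modulus at $\lambda+i$. For a quadratic factor,
$$
\big|(\lambda+i-\alpha)^2+\beta^2\big|^2-\big|(\lambda-i-\alpha)^2+\beta^2\big|^2=8y\big[(x-\alpha)^2+y^2+1-\beta^2\big].
$$
If $y^2>\max(Y^2-1,0)$, then this is positive and $Q(\lambda+i)\neq0$. Hence $|Q(\lambda+i)|>|Q(\lambda-i)|$, and (2.2) gives $t(\lambda)Q(\lambda)\ne0$. It follows that $Y^2\le\max(Y^2-1,0)$. So $Y=0$, and $tQ$ has only real zeroes.

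Let $x_l$ be the zeroes of $Q$. For $y>0$,
$$
\partial_y\ln|Q(x+iy)|=-\partial_x\arg Q(x+iy)=\sum_l\frac{y}{(x-x_l)^2+y^2}>0. \tag{3.5}
$$
In particular, $|Q(x+iy)|$ increases with $|y|$. Define a continuous function $Z$ by $i^NQ(x+i)=|Q(x+i)|e^{-iZ(x)}$. Then
$$
Z'(x)=\sum_l\frac1{1+(x-x_l)^2}>0,\qquad t(x)Q(x)=2g^N|Q(x+i)|\cos Z(x). \tag{3.6}
$$
Thus the zeroes of $tQ$ are simple. We order the roots as $\tau_1<\dots<\tau_N$.

Between two consecutive roots there is a point where $|\cos Z|=1$. At this point, $|t|=2g^N|Q(x+i)/Q(x)|>2g^N$. Consequently, $t-c$ has $N$ real roots $r_k$ whenever $-2g^N\le c\le2g^N$. Given $x$, choose $c=\pm2g^N$ so that $|t(x)-c|\ge g^N$. By the superadditivity of the geometric mean,
$$
|t(x+iy)-c|^{2/N}=\prod_k\big[(x-r_k)^2+y^2\big]^{1/N}\ge|t(x)-c|^{2/N}+y^2\ge g^2+y^2 .
$$
This proves (3.4).

### 3.3 The non-linear equation

Set
$$
a(\lambda)=(-1)^N\frac{Q(\lambda-i)}{Q(\lambda+i)} .
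$$
Functions of this type are the unknowns in the equations of Klümper, Batchelor and Pearce and of Destri and de Vega [21]. By (3.5), $|a|<1$ in the upper half-plane, and $a=e^{2iZ}$ on $\mathbb R$.

Let $y=\Im\lambda\ge1/2$ and $B=(1+y^2/g^2)^{N/2}$. Then $|Q(\lambda-i)|\le|Q(\lambda)|\le|Q(\lambda+i)|$. Equations (2.2) and (3.4) give $|Q(\lambda+i)/Q(\lambda)|\ge\max(1,B-3)\ge B/4$. Therefore
$$
|a(\lambda)|\le\Big|\frac{Q(\lambda)}{Q(\lambda+i)}\Big|\le4\Big(1+\frac{y^2}{g^2}\Big)^{-N/2},\qquad y\ge\frac12 . \tag{3.7}
$$

Equation (2.2) can be written as $R(\lambda)=R(\lambda+i)(1+a(\lambda))$. Iterating and using Statement A, we obtain, for $\Im\lambda>0$,
$$
\ln Q(\lambda)=\ln w+iN\lambda\ln g+\sum_k\ln\Gamma\big(-i(\lambda-\tau_k)\big)+\sum_{n\ge0}\ln\big(1+a(\lambda+in)\big). \tag{3.8}
$$
All branches are principal, except that of $\ln w$, which is arbitrary. The last sum plays the role of the integral term in [16, 18]. For $\Im\lambda\ge1$, it is controlled by
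$$
\sum_{n\ge0}|a(\lambda+in)|\le\epsilon_N:=4\sum_{n\ge1}\Big(1+\frac{n^2}{g^2}\Big)^{-N/2}. \tag{3.9}
$$

### 3.4 Bethe equations for the roots of $t$

By (3.6), there are integers $I_1<\dots<I_N$ such that
$$
Z(\tau_j)=\pi\big(I_j+\tfrac12\big).
$$
They define the *label of the eigenstate*. The number of zeroes of $Q$ between $\tau_j$ and $\tau_{j+1}$ is $I_{j+1}-I_j-1$.

**Statement C.** *For every $N\ge2$, every $g>0$ and every eigenstate,*
$$
\big|N\,\Xi_{\mu_\tau}(\tau_j)-(I_j-\bar I)\big|\le\epsilon_N,\qquad j=1,\dots,N. \tag{3.10}
$$
*Furthermore,*
$$
\max_j|\tau_j|\le C\Big(1+\frac1N\max_j|I_j-\bar I|\Big), \tag{3.11}
$$
*where $C$ does not depend on $N$ or on the state, and is locally bounded in $g$.*

We make two remarks before the proof.

i) At fixed $g$, one has $\epsilon_N=O\big((1+g^{-2})^{-N/2}\big)$. No smallness of $g$ is required.

ii) At fixed $N$, one has $\epsilon_N\to0$ when $g\to0$.

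For the proof, take the imaginary part of (3.8) at $\lambda=x+i$. Since $|\arg(1+a)|\le\pi|a|/2$ for $|a|<1$, we get
$$
Z(x)=\pi N\,\Xi_{\mu_\tau}(x)+\text{const}+e(x),\qquad|e(x)|\le\pi\epsilon_N/2 . \tag{3.12}
$$
Evaluate this at $\tau_j$ and subtract the average over $j$. This gives (3.10).

For any $M$, there is a constant $C_M$ such that $\theta(x)\ge Mx-C_M$ on $x\ge0$. Since $\sum_k(\tau_N-\tau_k)=N\tau_N$, it follows that $\pi\,\Xi_{\mu_\tau}(\tau_N)\ge(M+\nu/2)\tau_N-C_M$. We choose $M=1+|\nu|$ and use (3.10) to bound $\tau_N$. The root $\tau_1$ is treated in the same way, which proves (3.11).

## 4 Equivalence of eigenstates and Bethe integers

**Statement D.** *For every $N\ge2$ and $g>0$, each label belongs to exactly one eigenstate. The label of the ground state consists of consecutive integers.*

Equivalently, for any non-negative integers $n_1,\dots,n_{N-1}$, exactly one eigenstate has $n_j$ zeroes of $Q$ between $\tau_j$ and $\tau_{j+1}$ for all $j$. The proof occupies the next three subsections.

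### 4.1 The label determines the eigenstate

Let $u=-\Im\ln Q$ in the upper half-plane, with the branch (3.8). We normalise $Z$ by $Z(x)=u(x+i)-N\pi/2$. Equation (3.8) gives
$$
u(\lambda)-u(\lambda+i)=\sum_k\arg\big(-i(\lambda-\tau_k)\big)-\arg\big(1+a(\lambda)\big).
$$
Let $\langle\cdot\rangle$ denote the nearest integer. On the real axis, $\arg(1+e^{2iZ})=Z-\pi\langle Z/\pi\rangle$. Hence, away from the zeroes of $tQ$,
$$
u(x+i0)=M_I(Z(x)),\qquad M_I(z)=\pi\Big[N+\langle z/\pi\rangle-\#\big\{j:\pi(I_j+\tfrac12)<z\big\}\Big]. \tag{4.1}
$$
Outside its discrete set of exceptional points, $M_I$ is non-decreasing. It depends only on the integers $I_j$.

Now let $(t,Q)$ and $(\tilde t,\tilde Q)$ have the same label. Changing the sign of $\tilde Q$ and the branch of $\ln\tilde w$ shifts $\tilde Z$ by any desired multiple of $\pi$. We may thus assume that $\tilde I_j=I_j$.

The difference $u-\tilde u$ is bounded in the upper half-plane. Indeed, the last sum in (3.8) has a bounded imaginary part. In the remaining terms, write $\ln\Gamma(z)=\ln\Gamma(1+z)-\ln z$ and expand $\ln\Gamma(1+z)$ in $\tau_k$. The first order terms vanish because $\sum\tau_k=\sum\tilde\tau_k=0$. The remainders are bounded because $(\ln\Gamma)''$ is bounded on $\Re z\ge1$.

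We conclude by the sliding method [22]. Since $T(x)\to+\infty$ at infinity, (3.12) shows that, for each $s>0$,
$$
Z(x+s)-Z(x)\to+\infty\qquad\text{as }|x|\to\infty. \tag{4.2}
$$
As $Z-\tilde Z$ is bounded, the continuous function $Z^{-1}(\tilde Z(x))-x$ tends to zero at infinity. Suppose that it takes a positive value, and let $s>0$ be its maximum. Then $Z(x+s)\ge\tilde Z(x)$ for all $x$, with equality at some $x_0$.

Consider the harmonic function $v(\lambda)=u(\lambda+s)-\tilde u(\lambda)$. By (3.5), $v\ge u-\tilde u$, so $v$ is bounded below. By (4.1), its boundary values are non-negative outside a discrete set. Hence $v\ge0$ in the half-plane. But $v(x_0+i)=0$, so $v$ vanishes identically, which contradicts (4.2).

Therefore $\tilde Z\le Z$, and by symmetry $\tilde Z=Z$. It follows that $\tilde\tau_j=\tau_j$ for all $j$. Since joint eigenvalues are simple, the two eigenstates coincide.

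### 4.2 Deformation of the coupling constant

Fix $N$. We first establish a compactness property.

*Let $g_m\to g>0$, and let $t_m$ be eigenvalues at coupling $g_m$ with $t_m\to t$. Then $t$ is an eigenvalue at coupling $g$, and it has the same label as $t_m$ for large $m$.*

Normalise $Q_m$ by $|w_m|=1$. By (3.5), (3.8) and (3.9), for $|y|\le Y$ and $Y\ge1$,
$$
|Q_m(x+iy)|\le|Q_m(x+iY)|\le e^{\epsilon_N(g_m)}|G_m(x+iY)| .
$$
So (2.3) holds uniformly in $m$, and every subsequence has a further subsequence converging to a solution $Q$ of (2.2)–(2.3). By (3.7) and (3.8), $|Q_m|\ge|G_m|/2$ in a fixed upper half-plane, so $Q\ne0$. The functions $Z_m$ converge locally uniformly to $Z$, modulo $2\pi$. Hence the integers $I_{j+1}-I_j$ converge, which proves the property.

Fix a label, and let $\Omega\subset(0,\infty)$ be the set of couplings at which it occurs. By (3.11) and compactness, $\Omega$ is closed.

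To see that $\Omega$ is open, let $g\in\Omega$ and $g_m\to g$. Choose a number $E_*$ which exceeds the energy of the state in question and is not an eigenvalue of $\mathsf H$. By the min-max principle, the eigenvalues of $\mathsf H$ are continuous in $g$. For large $m$, the number $d$ of eigenstates with energy below $E_*$ is thus the same at $g_m$ and at $g$.

The $d$ polynomials at coupling $g_m$ are bounded, because their roots are real and $\sum\tau_k^2<2E_*$. Along a subsequence, they converge to eigenvalues at coupling $g$ with energy below $E_*$ and with the same labels. These labels are distinct by Subsection 4.1. So the $d$ limits are distinct, and they exhaust the eigenstates below $E_*$. The given label therefore occurs at $g_m$ along a subsequence. As the sequence $g_m$ was arbitrary, $\Omega$ is open.

Thus the set of labels that occur does not depend on $g$. The ground state of $\mathsf H$ is non-degenerate, so the compactness property also shows that its label does not depend on $g$.

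### 4.3 Counting at weak coupling

Let $g\to0$, so that $L=N\nu\to\infty$. Put $\ell=\nu-3\ln L$, and consider the simplex on which $x_n-x_{n+1}<\ell$ for all $n$. There the potential is at most $NL^{-3}$. In the variables $X_n=x_n+n\ell$, the simplex is $X_1<\dots<X_N<X_1+N\ell$.

For each label, the function
$$
\det\big[e^{ik_jX_n}\big]_{j,n},\qquad k_j=\frac{2\pi(I_j-\bar I)}{N\ell},
$$
has zero total momentum and vanishes on the boundary. It is an eigenfunction of the kinetic energy, and different labels give independent functions.

Fix $r>0$, and let $d(r)$ be the number of labels with $\sum_j(I_j-\bar I)^2\le r^2$. By the min-max principle, $\mathsf H$ has at least $d(r)$ eigenstates with $L^2E\le2\pi^2r^2+o(1)$. For these states $\tau_j=O(1/L)$, and (3.10) gives
$$
2\pi(I_j-\bar I)=L\tau_j+o(1).
$$
The values of $\sum_j(I_j-\bar I)^2$ form a discrete set, so the labels of these states satisfy $\sum_j(I_j-\bar I)^2\le r^2$ for small $g$. They are distinct, hence all $d(r)$ labels occur.

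Since $r$ is arbitrary, every label occurs. Taking the smallest $r$ with $d(r)>0$ identifies the label of the ground state. This completes the proof of Statement D.

### 4.4 Comparison with the solutions to Sutherland's equations

**Statement E.** *Fix $g>0$. There are constants $N_0$ and $C$ with the following property. For $N\ge N_0$ and for every label, equations (2.5) have exactly one real solution $k$ such that $\Xi_{\mu_k}$ is strictly increasing. The eigenstate with this label satisfies*
$$
\Big(\sum_j(\tau_j-k_j)^2\Big)^{1/2}\le C\,(1+g^{-2})^{-N/2}.
$$

Uniqueness is proved in Appendix C.2. For existence, we first bound $\sigma_{\mu_\tau}$ from below. For $y\ge1$, the sum in (3.5) is at most $yZ'(x)$. Integrating over $1\le y\le2$ and using (3.7), we find
$$
\tfrac32Z'(x)\ge\ln\Big|\frac{Q(x+2i)}{Q(x+i)}\Big|\ge\frac N2\ln(1+g^{-2})-\ln4 .
$$
So $Z'\ge cN$ for large $N$, with $c>0$. Since $T'$ is bounded, (3.12) gives, for any $h>0$,
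$$
\sigma_{\mu_\tau}(x)\ge\frac c\pi-\frac{\epsilon_N}{Nh}-C'h .
$$
Choose $h$ small, and then $N$ large. Using the bound on $T'$ once more, we obtain $c_1,r>0$, depending only on $g$, such that $\sigma_{\mu_k}\ge c_1$ on $\mathbb R$ whenever $k$ is within Euclidean distance $r$ of $\tau$.

On the hyperplane $\sum k_j=0$, the vector with components $N\,\Xi_{\mu_k}(k_j)-(I_j-\bar I)$ is the gradient of a function $\mathcal Y(k)$. For $\sum v_j=0$, its Hessian satisfies
$$
N\sum_j\sigma_{\mu_k}(k_j)\,v_j^2-\sum_{j,l}T(k_j-k_l)\,v_jv_l\ \ge\ c_1N\sum_jv_j^2
$$
on this ball, by (C.2). By (3.10), the gradient at $\tau$ has norm at most $\sqrt N\epsilon_N$. For large $N$, the function $\mathcal Y$ therefore has a critical point within distance $2\epsilon_N/(c_1\sqrt N)$ of $\tau$. This is the required solution.

## 5 The thermodynamic limit

In this section, $g$ is fixed and $N\to\infty$. Let $\mathcal A\subset\mathcal P$ be the convex set of probability densities $\rho$ such that $\rho\le\sigma_\rho$ almost everywhere. For such densities, $\sigma_\rho>0$ by (C.3), and $\Xi_\rho$ is an increasing bijection of $\mathbb R$.

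We write $m_\rho$ for the image of $\rho$ under $\Xi_\rho$. It has density $(\rho/\sigma_\rho)\circ\Xi_\rho^{-1}\le1$. The Yang–Yang entropy is
$$
S(\rho)=\int\sigma_\rho\,h\Big(\frac{\rho}{\sigma_\rho}\Big)dx=\int h\big(m_\rho(\xi)\big)\,d\xi,\qquad h(n)=-n\ln n-(1-n)\ln(1-n).
$$

### 5.1 Limits of eigenstates and the ground state

Represent each label by the unique set $I$ with $0\le\bar I<1$, and put $m_I=N^{-1}\sum_j\delta_{I_j/N}$. Let $\mathcal P_A$ be the weakly compact subset of $\mathcal P$ on which the second moment is at most $A$.

*If a sequence of eigenstates has $\mu_\tau\in\mathcal P_A$ and $\mu_\tau\to\mu$ weakly, then $\mu$ has a density $\rho\in\mathcal A$. Moreover,*
$$
\int\varphi\,dm_I\to\int\varphi\,dm_\rho \tag{5.1}
$$
*for every uniformly continuous function $\varphi$.*

Indeed, $Z$ is increasing and takes values in $\pi(\mathbb Z+\frac12)$ at the roots. By (3.12), the number of roots in $(x,x')$ is at most $N[\Xi_{\mu_\tau}(x')-\Xi_{\mu_\tau}(x)]+\epsilon_N+1$. In the limit, $\mu((x,x'))\le\Xi_\mu(x')-\Xi_\mu(x)$, which means that $\mu\in\mathcal A$. Then (5.1) follows from (3.10) and the continuity properties in Appendix C.1.

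By Appendix C.2, $\rho$ is determined by $m_\rho$. Together with (3.11), this gives the following converse.

*If $\max_j|I_j|=O(N)$ and $m_I\to m$ weakly, then the roots stay bounded, and $\mu_\tau$ converges to the unique $\rho\in\mathcal A$ with $m_\rho=m$.*

**Statement F.** *For every $\nu\in\mathbb R$, the ground state energy $E_0$ satisfies*
$$
\lim_{N\to\infty}\frac{E_0}{N}=\frac12\int_{-B}^{B}x^2\rho(x)\,dx .
$$
*Here $\rho$ is the unique element of $\mathcal A$ that is supported on an interval $[-B,B]$ and solves Sutherland's integral equation*
$$
\rho(x)=\frac{\nu}{2\pi}+\int_{-B}^BT(x-y)\rho(y)\,dy,\qquad|x|\le B .
$$

By Statement D, the measure $m_I$ of the ground state converges to the Lebesgue measure on $[-\frac12,\frac12]$. This measure equals $m_\rho$ exactly when $\rho=\sigma_\rho$ on an interval and $\rho=0$ outside it. The interval is symmetric by uniqueness, and the energy converges because the roots are bounded.

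### 5.2 The free energy

Let $V$ be a continuous function with $V(x)\ge cx^2-C$ for some $c>0$. Define the partition function
$$
\mathcal Z_N=\sum_{\text{eigenstates}}\exp\Big(-\sum_{j=1}^NV(\tau_j)\Big).
$$
For $V(x)=\beta x^2/2$, this is $\operatorname{tr}e^{-\beta\mathsf H}$. For polynomial $V$, it is the partition function of a generalised Gibbs ensemble.

**Statement G.** *For every $\nu\in\mathbb R$,*
$$
\lim_{N\to\infty}\frac1N\ln\mathcal Z_N=\max_{\rho\in\mathcal A}\mathcal F(\rho),\qquad\mathcal F(\rho)=S(\rho)-\int V\rho\,dx. \tag{5.2}
$$
*The maximiser $\rho_*$ is unique. In the ensemble, the probability that $\mu_\tau$ lies outside a given weak neighbourhood of $\rho_*$ is exponentially small in $N$.*

*One has $\rho_*=\sigma_{\rho_*}/(1+e^{\varepsilon})$, where, for some constants $b_0$ and $b_1$, the function $\varepsilon$ solves the Yang–Yang equation*
$$
\varepsilon(x)=V(x)-b_0-b_1x-\int T(x-y)\ln\big(1+e^{-\varepsilon(y)}\big)\,dy. \tag{5.3}
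$$
*The limit (5.2) equals*
$$
-b_0+\frac{\nu}{2\pi}\int\ln\big(1+e^{-\varepsilon(x)}\big)\,dx. \tag{5.4}
$$

Two remarks precede the proof.

i) The constants $b_0$ and $b_1$ are conjugate to the particle number and to the total momentum. If $V$ is even, then $\rho_*$ is even by uniqueness, and $b_1=0$.

ii) The statement covers all temperatures and all $\nu$, including compressed chains with $\nu\le0$.

The properties of the maximiser are proved in Appendix B. Here we prove (5.2) and the concentration, by a large deviation argument in the spirit of [10]. By Statement D, the sum defining $\mathcal Z_N$ runs over all sets $I$ with $0\le\bar I<1$.

**Upper bound.** Let $\Phi$ be the class of continuous functions $\varphi$ such that $\varphi(\xi)=|\xi|$ for large $|\xi|$. For $\varphi\in\Phi$,
$$
\sum_Ie^{-N\int\varphi\,dm_I}\le\prod_{n\in\mathbb Z}\big(1+e^{-\varphi(n/N)}\big)=e^{N(\Lambda(\varphi)+o(1))},\qquad\Lambda(\varphi)=\int\ln(1+e^{-\varphi})\,d\xi . \tag{5.5}
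$$
By (3.10) and (C.4), we have $\int|\xi|\,dm_I\le C+\frac c2\int x^2d\mu_\tau$. Thus a state with $\mu_\tau\notin\mathcal P_A$ satisfies
$$
\int V\,d\mu_\tau\ge\frac{cA}2-C+\int|\xi|\,dm_I .
$$
By (5.5), such states contribute at most $e^{-N(cA/2-C')}$ to $\mathcal Z_N$, with $C'$ independent of $A$. This is negligible for large $A$.

Next, fix $\eta>0$ and $\mu\in\mathcal P_A$. If $\mu\notin\mathcal A$, then by Subsection 5.1 some neighbourhood of $\mu$ in $\mathcal P_A$ contains no $\mu_\tau$ for large $N$.

If $\mu=\rho\in\mathcal A$, use (B.1) to choose $\varphi\in\Phi$ with $\int\varphi\,dm_\rho+\Lambda(\varphi)\le S(\rho)+\eta$. By (5.1) and lower semicontinuity, there is a neighbourhood of $\rho$ in which, for large $N$,
$$
\int\varphi\,dm_I\le\int\varphi\,dm_\rho+\eta,\qquad\int V\,d\mu_\tau\ge\min\Big(\int V\rho\,dx,\ \frac1\eta\Big)-\eta .
$$
By (5.5), this neighbourhood contains at most $e^{N(S(\rho)+2\eta+o(1))}$ eigenstates.

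Take a finite subcover and let $\eta\to0$, noting that $S$ is bounded on $\mathcal A\cap\mathcal P_A$. We conclude that, for any closed set $\mathcal C\subset\mathcal P_A$, the states with $\mu_\tau\in\mathcal C$ contribute at most $\exp N\big(\sup_{\mathcal C\cap\mathcal A}\mathcal F+o(1)\big)$. This gives the upper bound in (5.2). Since $\mathcal F$ is upper semicontinuous and has a unique maximiser, it also gives the concentration once the lower bound is known.

**Lower bound.** By Appendix B.3, it suffices to prove that $\liminf N^{-1}\ln\mathcal Z_N\ge\mathcal F(\rho)$ for $\rho\in\mathcal A$ with compact support. The measure $m=m_\rho$ then has compact support and mean zero.

Cover its support by disjoint intervals $J$ of length $\eta$. In each set $NJ\cap\mathbb Z$, choose $Nm(J)+O(1)$ integers in all possible ways, and place the remaining $O(1)$ integers in one additional interval. By Stirling's formula and the concavity of $h$, the number of sets so obtained is at least
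$$
\exp\Big(N\sum_J\eta\,h\big(m(J)/\eta\big)-o(N)\Big)\ge e^{NS(\rho)-o(N)} .
$$
Let $\eta$ tend to zero sufficiently slowly with $N$. A translation by $o(N)$ brings each of these sets to the normalisation $0\le\bar I<1$, and each label is obtained at most $O(N)$ times.

For these labels, $\max|I_j|=O(N)$ and $m_I\to m$ uniformly. By Statement D, each of them belongs to an eigenstate. By Subsection 5.1, these eigenstates have bounded roots and $\mu_\tau\to\rho$ uniformly, so $\int V\,d\mu_\tau\to\int V\rho\,dx$. The lower bound follows.

## Conclusion

We have shown that the Baxter functions of the closed Toda chain have only real zeroes, and that the positions of these zeroes classify the eigenstates. The non-linear term in the exact quantisation conditions is then exponentially small in $N$, for all states and at any coupling. This proves Sutherland's description of the spectrum and the Yang–Yang thermodynamics derived from it. Our estimates are not uniform in the classical limit $g\to\infty$, and they do not address the dynamical predictions of generalised hydrodynamics.

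## A The infinite determinant

Consider the half-infinite tridiagonal matrix with unit diagonal whose off-diagonal entries in row $n\ge1$ are $g^N/t(\lambda+in)$. Its principal determinants converge to
$$
K(\lambda)=\sum_{D}\ \prod_{n\in D}\big(-b(\lambda+in)\big),
$$
where $D$ runs over the finite sets of positive integers with no two consecutive elements.

Indeed, if $y_0>2\max|\tau_k|$ and $\Im\lambda\ge y_0$, then $|b(\lambda+in)|\le C(|\lambda|+n)^{-2N}$. The series thus converges normally, and
$$
|K(\lambda)-1|\le\exp\Big(\sum_{n\ge1}|b(\lambda+in)|\Big)-1=O(|\lambda|^{1-2N}).
$$
Splitting the sum for $K(\lambda-i)$ according to whether $1\in D$ gives the recurrence in (3.2).

## B The variational problem

### B.1 Existence and uniqueness of the maximiser

For $0\le n\le1$, one has $h(n)=\inf_{\varphi\in\mathbb R}[n\varphi+\ln(1+e^{-\varphi})]$. Hence
$$
S(\rho)=\inf_{\varphi\in\Phi}\Big[\int\varphi\,dm_\rho+\Lambda(\varphi)\Big]. \tag{B.1}
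$$
To approach the infimum, take $\varphi=|\xi|$ outside a large interval. Inside it, truncate the pointwise minimiser and approximate it boundedly by continuous functions.

By (B.1) and Appendix C.1, $\mathcal F$ is upper semicontinuous on the compact sets $\mathcal A\cap\mathcal P_A$. Taking $\varphi=|\xi|$ and using (C.4) gives $\mathcal F(\rho)\le C-\frac c2\int x^2\rho\,dx$.

Let $\rho_r$ be the uniform density on $[-r,r]$. By (C.1), there are $r_0\ge1$ and $c_0>0$ such that
$$
\sigma_{\rho_r}(x)-\rho_r(x)\ge c_0\ln(2+|x|)\qquad\text{for }r\ge r_0. \tag{B.2}
$$
So $\rho_r\in\mathcal A$ and $\mathcal F(\rho_r)$ is finite. A maximiser $\rho_*$ therefore exists.

The function $(\rho,\sigma)\mapsto\sigma h(\rho/\sigma)$ is concave, and strictly so except along rays. Since $\sigma_\rho$ is affine in $\rho$, two maximisers have the same ratio $n=\rho/\sigma_\rho$. Their difference $d$ then satisfies $d=n\,(T*d)$, so that $\int d\,(T*d)\,dx\ge0$. By (C.2), $d=0$.

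### B.2 The Yang–Yang equation

Write $\sigma_*=\sigma_{\rho_*}$ and $n=\rho_*/\sigma_*$. Let $\rho\in\mathcal A$ with $\int V\rho\,dx<\infty$. Differentiate $\mathcal F$ at $\rho_*$ in the direction of $\rho$. By concavity and monotone convergence,
$$
\mathcal D(\rho):=-\int\big[\rho\ln n+(\sigma_\rho-\rho)\ln(1-n)\big]dx-\int V\rho\,dx\ \le\ \mathcal D(\rho_*)=\mathcal F(\rho_*). \tag{B.3}
$$
Taking $\rho=\rho_r$ shows that $0<n<1$ almost everywhere and that $\ln n$ is locally integrable. It also shows that $W=-\ln(1-n)$ is integrable against $\ln(2+|x|)$. Put
$$
\varepsilon=\ln\frac{1-n}{n},\qquad\Psi=\varepsilon+T*W-V .
$$
Then $W=\ln(1+e^{-\varepsilon})$, the function $\Psi$ is locally integrable, and
$$
\mathcal D(\rho)=\int\Psi\rho\,dx+\frac{\nu}{2\pi}\int W\,dx. \tag{B.4}
$$

We first show that $n$ stays away from $1$. Let $j\in\mathbb Z$, and let $U\subset[j,j+1]$ be a set of positive measure on which $\rho_*$ is bounded away from zero. Set $d=\chi-\mathbf 1_U/|U|$. Here $\chi$ is affine on $[0,1]$, vanishes elsewhere, and is chosen so that $\int d\,dx=\int xd\,dx=0$. Uniformly in $U$,
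$$
|\chi|\le C(1+|j|),\qquad|T*d|\le C(1+|j|)\ln(2+|x|).
$$
Take $M=C'(1+|j|)$ with $C'$ large. By (B.2), the function $\rho_*+s\,[M(\rho_{r_0}-\rho_*)+d]$ belongs to $\mathcal A$ for small $s>0$. Then (B.3) and (B.4) show that the average of $\Psi$ over $U$ is at least $-C''(1+|j|)$.

It follows that $\Psi\ge-C(1+|x|)$ almost everywhere. Since $V$ grows at least quadratically, $\varepsilon$ is bounded below. With (C.3), this gives
$$
\sigma_*-\rho_*\ge c_2\ln(2+|x|)\qquad\text{for some }c_2>0. \tag{B.5}
$$

Now let $d$ be any bounded function supported in $\{|x|\le r,\ \rho_*\ge1/r\}$, with $\int d\,dx=\int xd\,dx=0$. By (B.5), $\rho_*\pm sd\in\mathcal A$ for small $s$. Hence $\int\Psi d\,dx=0$. Letting $r\to\infty$, we obtain $\Psi=-b_0-b_1x$ almost everywhere, which is (5.3). Formula (5.4) follows from (B.4).

### B.3 Approximation by densities with compact support

Restrict $\rho_*$ to $[-r,r]$. Restore its mass and its mean by adding $(\alpha_r+\beta_rx)\rho_*\mathbf 1_{[-1,1]}$, and call the result $\rho^{(r)}$. When $r\to\infty$, the coefficients $\alpha_r$ and $\beta_r$ tend to zero, and
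$$
|T*(\rho^{(r)}-\rho_*)|\le o(1)\ln(2+|x|).
$$
By (B.5), $\rho^{(r)}\in\mathcal A$ for large $r$. Moreover, $\int V\rho^{(r)}dx\to\int V\rho_*\,dx$, and $\liminf S(\rho^{(r)})\ge S(\rho_*)$ by Fatou's lemma. Thus $\mathcal F(\rho^{(r)})\to\mathcal F(\rho_*)$.

## C The scattering kernel

### C.1 Elementary properties

With $\psi=\Gamma'/\Gamma$ and $\gamma$ Euler's constant,
$$
\pi T(x)=\Re\psi(1+ix)=-\gamma+\int_0^\infty\frac{1-\cos\omega x}{e^\omega-1}\,d\omega .
$$
Consequently,
$$
|\pi T(x)-\ln(2+|x|)|\le C,\qquad|T'(x)|\le C. \tag{C.1}
$$
Let $d$ be a real signed measure of total mass zero which integrates $\ln(2+|x|)$, and let $\hat d$ be its Fourier transform. Fubini's theorem gives
$$
\iint T(x-y)\,d(dx)\,d(dy)=-\frac1\pi\int_0^\infty\frac{|\hat d(\omega)|^2}{e^\omega-1}\,d\omega\le0, \tag{C.2}
$$
with equality only if $d=0$.

Let $P(x)=1/(\pi(1+x^2))$. The function $\Re\psi(1-iz)$ is harmonic, with logarithmic growth, in the upper half-plane. The relation $\psi(1+z)=\psi(z)+1/z$ therefore gives $P*T=T+P$. For $\rho\in\mathcal A$, it follows that $\sigma_\rho=P*(\sigma_\rho-\rho)>0$. Combining this with (C.1), we get
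$$
\sigma_\rho(x)\ge c_\rho\ln(2+|x|)\qquad\text{for some }c_\rho>0. \tag{C.3}
$$

Finally, (C.1) implies
$$
|\Xi_\mu(x)|\le C\Big(1+|x|^{4/3}+\int|y|^{4/3}d\mu(y)\Big). \tag{C.4}
$$
On $\mathcal P_A$, the function $|x|^{4/3}$ is uniformly integrable. So weak convergence of $\mu$ in $\mathcal P_A$ implies locally uniform convergence of $\Xi_\mu$. It also implies convergence of $\int\varphi(\Xi_\mu)\,d\mu$ for every continuous $\varphi$ of at most linear growth. In particular, $\mathcal A\cap\mathcal P_A$ is closed, being defined by the inequalities $\mu((x,x'))\le\Xi_\mu(x')-\Xi_\mu(x)$.

### C.2 Uniqueness for the Bethe equations

*Let $\mu_0,\mu_1\in\mathcal P$, and suppose that $\Xi_{\mu_0}$ and $\Xi_{\mu_1}$ are strictly increasing. If the image of $\mu_0$ under $\Xi_{\mu_0}$ equals the image of $\mu_1$ under $\Xi_{\mu_1}$, then $\mu_0=\mu_1$.*

Let $F_0$, $F_1$ and $M$ be the distribution functions of $\mu_0$, of $\mu_1$ and of the common image. Then $F_a=M\circ\Xi_{\mu_a}$ for $a=0,1$. Put $f=F_1-F_0$. The moment assumptions give $(1+|x|)f\in L^1$ and $\int f\,dx=0$. An integration by parts gives $\Xi_{\mu_1}-\Xi_{\mu_0}=T*f$.

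Since $M$ is non-decreasing, $f\,(T*f)\ge0$ pointwise. By (C.2), $f=0$.
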